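\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newenvironment{proof}{\noindent{\sl Proof.}\ }{ $\diamondsuit$\par\medskip}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\DD}{\mathcal D}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\begin{document}
\title{On the $p$-Class Groups of Cyclotomic Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove cases of the Cohen--Lenstra heuristics for the $p$-torsion of class groups of function fields
of characteristic $p$, over a fixed field of constants. We deduce that, for every $q\geq5$, Anderson's
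analogue of the Kummer--Vandiver conjecture fails for a positive proportion of the primes of $\F_q[T]$.
\end{abstract}

Fix a finite field $\F_q$ of characteristic $p$. To a prime $P$ of $\F_q[T]$ of degree $d$, the Carlitz
module attaches the cyclotomic function field $K_P$. We ask how often, as $P$ varies, the components of
the $p$-part of $Cl^0(K_P)$ are non-trivial, and how often they are non-cyclic.

Goss and Feng showed that infinitely many primes are irregular (see \cite{FEN}). Cyclicity is tied to the
analogues of Vandiver's conjecture. Angl\`es \cite{ANG} compared two criteria for cyclicity and discussed
a conjecture of Goss, which has since been disproved \cite{GIR}. Another analogue is Anderson's
conjecture \cite{AND}, which says that the even part of Taelman's class module has no $P$-torsion.
Angl\`es and Taelman \cite{AT1,AT2} found counterexamples of the shape $P(T^p-T)$. For odd $q$, they
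argued heuristically that there should be at least $cX^{1/p}/\log X$ counterexamples of norm at most $X$.
We prove that, {\it for every $q\geq5$, a positive proportion of all primes are counterexamples}
(Theorem \ref{vandiver}). We also prove that, for every $q\geq4$, a positive proportion of the primes are
irregular (Theorem \ref{irregular}).

Both results come from a computation of moments. Let $\omega_P$ be the Teichm\"uller character, fix
$e\geq1$, and let $d$ be a multiple of $e$. We consider the component of the $p$-torsion of the Jacobian
attached to $\omega_P^{-(q^d-1)/(q^e-1)}$. We show that its moments of order $r$ have the Cohen--Lenstra
values if $4r<q-1$, and also for every $r\leq q-2$ if $e$ is large (Theorem \ref{moments}). We then turn to
quadratic fields. For $p\geq5$ and $q$ a large power of $p$, we show that {\it the mean size of the
$p$-torsion of the ideal class group is $2$ in the imaginary case and $1+1/p$ in the real case}
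(Theorem \ref{quadratic}).

The theorems of Ellenberg--Venkatesh--Westerland \cite{EVW} and Landesman--Levy \cite{LL}, and the recent
refinements \cite{KIM,MA}, concern groups of order prime to $q$. They depend on a comparison with
characteristic zero which is not available at $p$. For the $p$-part there are the conjectures of Cais,
Ellenberg and Zureick-Brown \cite{CEZ}. To our knowledge, for fixed $q$ and extensions of degree prime to
$p$, the only moments known so far come from parametrizations of fields of small degree, as in the
Davenport--Heilbronn theorem for $p=3$ (see \cite{BSW}). We obtain finitely many moments for each $q$.
They determine the distribution of the $p$-rank up to a small explicit error
(Proposition \ref{law}), but not exactly.

Our method is to fix the eigenvectors of the Hasse--Witt operator and to count the conductors. The
eigenvectors define a vector bundle on the projective line, and its splitting type controls the count.
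Primes are detected by theorems of Hayes and Sawin. In section 5 we count points through the dimension of
a singular locus, as Sawin \cite{SAW2} does, following Pugin, for Waring's problem.

\section{Notations}

We assume $q=p^s\geq3$, and write $A=\F_q[T]$, $k=\F_q(T)$, $k_\infty=\F_q((1/T))$. Primes are monic. For a
prime $P$ of $A$ of degree $d\geq2$, we use:\par
\noindent - $\Delta=\mathrm{Gal}(K_P/k)=(A/PA)^*$, with elements $\sigma_a$,\par
\noindent - $O$, the integral closure of $A$ in $K_P$, and $K_\infty=K_P\otimes_kk_\infty$,\par
\noindent - $Cl^0(K_P)$ and $Cl(O)$, the degree zero divisor class group and the ideal class group,\par
\noindent - $J[p]$, the group of geometric $p$-torsion points of the Jacobian of $K_P$,\par
\noindent - $\gamma$, the Frobenius of $\F_q$ acting on $J[p]$.\par
\noindent The places of $K_P$ above $\infty$ have degree one and decomposition group $\F_q^*$. We extend the
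degree function of $k_\infty$ to each of their completions.

Fix $e\geq1$ and put $Q=q^e$, $\F=\F_Q$, $R=\F[T]$, $R_\infty=\F((1/T))$. We write $R_{<m}$ and $R_{\leq m}$
for the spaces of polynomials of degree $<m$ and $\leq m$. We put $|u|=Q^{\deg u}$, and $\varphi$ is Euler's
function on $R$. For $x\in R_\infty$, $\res(x)$ is the coefficient of $T^{-1}$, $\{x\}$ is the fractional
part, and $\tau(x)=x(T^q)$. Thus $\tau$ is $\F$-linear. For $h\geq1$ let
$$V_h=\frac{R_\infty}{R+T^{-h}\F[[1/T]]}=H^1(\mathbb P^1_{\F},\OO(-h)).$$
This space has dimension $h-1$. The pairing $\res(G\alpha)$ identifies its dual with $R_{<h-1}$.

A prime $P$ of $A$ of degree $d=en$ is a product of $e$ primes of $R$ of degree $n$. Let $\DD_n$ be the set of
all the primes of $R$ obtained in this way. A prime of $R$ of degree $n$ lies in $\DD_n$ unless its
coefficients lie in a proper subfield of $\F$ containing $\F_q$. Hence $|\DD_n|=Q^n/n+O(Q^{n/2})$. For
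$D\in\DD_n$ dividing $P$, define $\chi_D:\Delta\to\F^*$ by
$$\chi_D(a)=\prod_{D(\theta)=0}a(\theta).$$
If we identify $A/PA$ with $\F(\theta)$, so that $\omega_P(a)=a(\theta)$, then
$$\chi_D=\omega_P^i,\qquad i=\frac{q^d-1}{q^e-1}.$$
For $e=1$ this is the $(q-1)$th power residue symbol. We have $\chi_D(c)=c^n$ for $c\in\F_q^*$. We put:
$$M_D=(J[p]\otimes_{\F_p}\F)(\chi_D^{-1}),$$
$$C_0(D)=(Cl^0(K_P)[p]\otimes_{\F_p}\F)(\chi_D^{-1}),\qquad C_1(D)=(Cl(O)\otimes_{\mathbb Z}\F)(\chi_D^{-1}).$$
Thus $C_0(D)$ is the subspace of $M_D$ fixed by $\gamma$. Let $\rho_\epsilon(D)=\dim_{\F}C_\epsilon(D)$ for
$\epsilon=0,1$. These are the minimal numbers of generators of the $\omega_P^{-i}$-components of the
$p$-parts of $Cl^0(K_P)$ and $Cl(O)$. They depend only on $P$ and $e$, since the $e$ characters $\chi_D$ are
conjugate.

Throughout, $q$ and $e$ are fixed and $n$ is large. Implied constants, and the constant $\delta>0$, may depend
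on $q$ and $e$, and $\delta$ may change from line to line. We use two standard bounds. First, a non-zero
$u\in R_{\leq n}$ has $Q^{o(n)}$ monic divisors, and $|u|/\varphi(u)=Q^{o(n)}$. Second, by B\'ezout's
inequality, if $Z\subset\mathbb A^N$ is defined by equations of degree at most $m$, then
\begin{equation}\label{bezout}
|Z(\F)|\leq m^NQ^{\dim Z}.
\end{equation}

\section{Class Groups and Gauss--Thakur Sums}

Let $D\in\DD_n$ divide $P$, and let $\F'=\F(\theta)$, where $D(\theta)=0$. On $K_P\otimes_{\F_q}\F'$ and
$K_\infty\otimes_{\F_q}\F'$, we let $\tau$ be the $q$th power on the first factor and the identity on the
second. Let $\lambda\neq0$ be a $P$-torsion point of the Carlitz module. For each root $\vartheta$ of $P$, we
have Thakur's Gauss sum
$$g_\vartheta=-\sum_{a\in\Delta}\sigma_a(\lambda)\otimes a(\vartheta)^{-1}.$$
From $\sigma_{Ta}(\lambda)=T\sigma_a(\lambda)+\sigma_a(\lambda)^q$ we get
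$\tau(g_\vartheta)=(\vartheta-T)g_\vartheta$. We use the normal basis theorem (\cite{AT2}, section 5). It says
that if $0\leq s_\vartheta\leq q-1$, and the $s_\vartheta$ are not all $q-1$, then
$\prod g_\vartheta^{s_\vartheta}$ is a basis over $\F'[T]$ of the component of $O\otimes\F'$ for the character
$a\mapsto\prod a(\vartheta)^{s_\vartheta}$. In particular, $y=\prod_{D(\vartheta)=0}g_\vartheta$ satisfies
$$(O\otimes\F)(\chi_D)=Ry,\qquad \tau(y)=(-1)^nDy.$$
It follows that $y$ has degree $n/(q-1)$ at every infinite place. Put
$$b=\Big\lceil\frac n{q-1}\Big\rceil,\qquad \Phi_D(\alpha)=(-1)^nD\,\tau(\alpha).$$
Then $\tau(\alpha y)=\Phi_D(\alpha)y$ for $\alpha\in R_\infty$. Since $n\leq(q-1)b$, the operator $\Phi_D$ acts
on $V_b$ and on $V_{b+1}$.

\begin{Lemma}\label{operator}
${}$\par
\noindent (1) The module $M_D$ is isomorphic to the dual of the largest subspace of $V_b$ on which $\Phi_D$
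is bijective, with $\gamma$ acting as the transpose of $\Phi_D$. In particular,
$\rho_0(D)=\dim\ker(\Phi_D-1\mid V_b)$.\par
\noindent (2) If $q-1$ divides $n$, then $\Phi_D$ fixes $T^{-b}\in V_{b+1}$, and
$$\rho_1(D)=\dim\ker(\Phi_D-1\mid V_{b+1})-1.$$
\end{Lemma}

\begin{proof}
(1) Let $X$ be the curve of $K_P$. The element $\alpha y$ is integral at the infinite places if and only if
$\deg\alpha\leq-b$. So $(H^1(X,\OO_X)\otimes\F)(\chi_D)=V_b\,y$, and the $q$-Frobenius acts on it by $\Phi_D$.
By Serre duality, the dual space is $(H^0(X,\Omega)\otimes\F)(\chi_D^{-1})$. The transposed operator is
$U\otimes1$, where $U$ is the $s$th power of the Cartier operator.

By \cite{SER}, logarithmic derivatives identify $J[p]\otimes_{\F_p}\Fb$ with the part of
$H^0(X,\Omega)\otimes_{\F_q}\Fb$ on which $U\otimes1$ is bijective. A logarithmic form is fixed by
$U\otimes\gamma^{-1}$, so $U\otimes1$ acts on it as $\gamma$. This proves (1) over $\Fb$. It then holds over
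$\F$, because matrices over $\F$ which are conjugate over $\Fb$ are conjugate over $\F$.

(2) Here $n=(q-1)b$ and $(-1)^n=1$ in $\F$, which gives the first assertion. By class field theory and
Artin--Schreier theory, $\Hom(Cl(O),\F_q)$ is the kernel of
$$O/(\tau-1)O\to K_\infty/(\tau-1)K_\infty.$$
By the snake lemma, this kernel is the cokernel of
$$\ker(\tau-1\mid K_\infty)\to\ker(\tau-1\mid K_\infty/O).$$
The source is $\F_q[\Delta/\F_q^*]$, and the kernel of the map is $\F_q$. Tensor with $\F$ and take
$\chi_D$-components. The source becomes a line, which injects since $\chi_D\neq1$. The target becomes
$\ker(\Phi_D-1\mid R_\infty/R)$. Finally, $\Phi_D$ strictly lowers degrees on $T^{-b-1}\F[[1/T]]$. So $\Phi_D-1$
is bijective on that space, and we may replace $R_\infty/R$ by $V_{b+1}$.
\end{proof}

\section{Vector Bundles on the Projective Line}

An element $\alpha=(\alpha_1,\dots,\alpha_r)$ of $V_h^r$ is the class of an extension
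\begin{equation}\label{extension}
0\to\OO^r\to\VV_\alpha\to\OO(h)\to0
\end{equation}
on $\mathbb P^1_\F$. Write $\VV_\alpha\simeq\bigoplus_{l=0}^r\OO(a_l)$ with $a_0\leq\cdots\leq a_r$. We call
$(a_l)$ the type of $\alpha$. We have $\sum a_l=h$. Also $a_0\geq0$, since neither $\OO^r$ nor $\OO(h)$ maps
non-trivially to a line bundle of negative degree.

\begin{Lemma}\label{types}
${}$\par
\noindent (1) We have $a_0=0$ if and only if $\alpha_1,\dots,\alpha_r$ are linearly dependent.\par
\noindent (2) Fix a type $(a_l)$ and $1\leq\nu\leq r$, and let $\sigma=a_0+\cdots+a_{\nu-1}$. The number of
$\alpha$ of this type is $O_r(Q^{(r-\nu)h+(r+1)\sigma})$.
\end{Lemma}

\begin{proof}
(1) We have $a_0=0$ if and only if $\Hom(\VV_\alpha,\OO)\neq0$. By (\ref{extension}), this space is the kernel
of the map $\F^r\to V_h$, $c\mapsto\sum c_l\alpha_l$.

(2) Let $\VV=\bigoplus\OO(a_l)$. Each $\alpha$ of this type is the class of an exact sequence
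$0\to\OO^r\to\VV\to\OO(h)\to0$. There are at most $Q^{r(h+r+1)}$ choices for the injection, and then fewer than
$Q$ for the surjection. The group $\mathrm{Aut}(\VV)$ acts on these sequences without changing their class. It
acts freely, because $\Hom(\OO(h),\OO^r)=0$. It contains
$\Hom(\bigoplus_{l<\nu}\OO(a_l),\bigoplus_{l\geq\nu}\OO(a_l))$, whose dimension is at least
$$\sum_{l<\nu\leq l'}(a_{l'}-a_l)=\nu h-(r+1)\sigma.$$
Dividing gives the bound.
\end{proof}

In the rest of this section and in the next one, we take $h=b$ and $1\leq r\leq q-2$, and we put
$$n_0=(q-1)b,\qquad w=\Big\lfloor\frac b{3q^3}\Big\rfloor.$$
Thus $0\leq n_0-n\leq q-2$, and we may assume $w\geq q$. We say that $\alpha\in V_b^r$ is {\it good} if
$qa_0\geq b+3w$, and {\it bad} otherwise. The entries of a good $\alpha$ are linearly independent.

We also write $\tau$ for the endomorphism $T\mapsto T^q$ of $\mathbb P^1_\F$. For $0\leq j\leq n_0$, pulling back
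and twisting (\ref{extension}) gives
$$0\to\OO(-b-j)^r\to\bigoplus_l\OO(qa_l-b-j)\to\OO(n_0-j)\to0.$$
The connecting map of this sequence is
$$\mu_j:R_{\leq n_0-j}\to V_{b+j}^r,\qquad E\mapsto E\,\tau(\alpha).$$
Its kernel is the $H^0$ of the middle term, and its cokernel is the $H^1$ of the middle term.

\begin{Lemma}\label{onto}
Let $\alpha$ be good, let $0\leq j\leq w$, and let $m$ be $n-j$ or $n-j-1$. Let $u$ be monic of degree at most
$w$. Then the map
$$R_{<m}\to V_{b+j+1}^r\times R/uR,\qquad E\mapsto(E\,\tau(\alpha),\,E\bmod u)$$
is surjective. The same holds over $\Fb$, for $u\in\Fb[T]$.
\end{Lemma}

\begin{proof}
Put $t=\deg u$ and $j'=n_0-m+t+1$. Then $j+t+1\leq j'\leq2w+q\leq3w$. Since $\alpha$ is good, the map
$\mu_{j'}:R_{<m-t}\to V_{b+j'}^r$ is surjective. Multiplication by $u$ maps $V_{b+j'}$ onto $V_{b+j+1}$. So the
multiples of $u$ in $R_{<m}$ map onto $V_{b+j+1}^r$. As $R_{<m}\to R/uR$ is surjective, we are done. The type of
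$\alpha$ does not change under extension of scalars.
\end{proof}

\begin{Proposition}\label{bad}
${}$\par
\noindent (1) The number of bad $\alpha\in V_b^r$ is $O(Q^{rb-w})$.\par
\noindent (2) Let $\Gamma\in GL_r(\F)$. Consider the pairs $(D,\alpha)$ such that $D\in\DD_n$, $\alpha$ is bad
with linearly independent entries, and $\Phi_D(\alpha)=\Gamma\alpha$. Their number is $O(Q^{n-w})$.
\end{Proposition}

\begin{proof}
There are at most $(b+1)^r$ types, so it suffices to save a factor $Q^{2w}$ for each bad type. Fix one. Let
$\nu\geq1$ be the number of $l$ with $qa_l<b+3w$, and put $\sigma=a_0+\cdots+a_{\nu-1}$. Since
$(r+1)(b+3w)\leq(q-1)(b+3w)<qb$, we have $\nu\leq r$.

(1) We have $\sigma<\nu(b+3w)/q$ and $r+1\leq q-1$. Hence
$$(r-\nu)b+(r+1)\sigma\leq rb-\nu(b/q-3w)\leq rb-2w,$$
and Lemma \ref{types} applies.

(2) Suppose first that $\sigma\geq3qw$. For a given $\alpha$, two solutions $D$ differ by an element of
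$\ker\mu_0$, and
$$\dim\ker\mu_0=\sum_l\max(0,qa_l-b+1)\leq q(b-\sigma)-(r+1-\nu)(b-1)+3\nu w.$$
Adding the exponent of Lemma \ref{types}, we find
$$(q-1)b-(q-1-r)\sigma+3\nu w+O(1)\leq n-\sigma+3(q-2)w+O(1).$$
This is at most $n-6w+O(1)$, as required.

Now suppose that $\sigma<3qw$. We show that there is no pair at all. Let $(D,\alpha)$ be one. View
$(-1)^nD$ as a section of $\OO(n_0)$. The equation $(-1)^nD\,\tau(\alpha)=\Gamma\alpha$ says that there is a
morphism
$$f:\VV_\alpha\to\tau^*\VV_\alpha$$
which induces $\Gamma$ on $\OO^r$ and $(-1)^nD:\OO(b)\to\OO(qb)$ on the quotients. The divisor of $\det f$ is
therefore $(D)+(n_0-n)\infty$, where $(D)$ is the closed point defined by $D$.

Let $\VV'=\bigoplus_{l\geq\nu}\OO(a_l)$ and $\mathcal W=\VV_\alpha/\VV'$. We have
$$qa_{\nu-1}\leq q\sigma<3q^2w\leq b/q\leq a_\nu,$$
so $\Hom(\VV',\tau^*\mathcal W)=0$. Hence $f$ induces a map $\mathcal W\to\tau^*\mathcal W$ whose determinant
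divides $\det f$. The divisor of this determinant has degree $(q-1)\sigma<n$. Since $(D)$ is a single point of
degree $n$, this divisor is at most $(n_0-n)\infty$. So $(q-1)\sigma\leq q-2$, and $\sigma=0$. By
Lemma \ref{types}, the entries of $\alpha$ are dependent, a contradiction.
\end{proof}

\section{Moments and Irregular Primes}

We say that $r\geq1$ is {\it admissible} in either of the following cases:\par
\noindent (a) $4r<q-1$;\par
\noindent (b) $r\leq q-2$ and $e\geq e_0(q)$.\par
\noindent Here $e_0(q)$ is a constant, depending only on $q$, which is large enough for Lemma \ref{squares} and
for the application of (\ref{sawin}) below.

We need two results on primes. Let $\psi$ be a non-trivial additive character of $\F$.

The first is due to Hayes (\cite{HAY}; see \cite{POL}, Lemmas 3, 5 and 6). For each $x\in R_\infty$ there is a
fraction $v/u$, with $u$ monic of degree at most $n/2$, such that
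\begin{equation}\label{hayes}
\sum_{D\ \mathrm{prime},\ \deg D=n}\psi(\res(xD))\ll Q^{3n/4}+
\begin{cases}Q^n/\varphi(u)&\text{if }\deg(x-v/u)<-n,\\0&\text{otherwise.}\end{cases}
\end{equation}

The second is due to Sawin (\cite{SAW1}, Theorem 1.2). Let $\Lambda$ be the von Mangoldt function. Let $0<c<1$,
and let $Q$ be large enough in terms of $c$. Then, for some $\delta>0$, uniformly for $E$ monic and squarefree of
degree $m\leq cn$ and for $a$ prime to $E$,
\begin{equation}\label{sawin}
\sum_{\substack{f\ \mathrm{monic},\ \deg f=n\\ f\equiv a\bmod E}}\Lambda(f)=\frac{Q^n}{\varphi(E)}
+O\big(Q^{(n-m)(1-\delta)}\big).
\end{equation}

\begin{Lemma}\label{squares}
Let $e\geq e_0(q)$. Let $\mathcal A$ be an affine space over $\F$ of monic polynomials of degree $m\leq n$.
Suppose that, for every monic $u\in\Fb[T]$ of degree at most $w$, the multiples of $u$ form an affine subspace
of codimension $\deg u$ in $\mathcal A_{\Fb}$. Then the proportion of elements of $\mathcal A$ which are
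divisible by the square of a polynomial of degree $>w/2$ is $O(Q^{-\delta n})$. Moreover, $\mathcal A$ contains a
squarefree polynomial.
\end{Lemma}

\begin{proof}
Put $z=\dim\mathcal A$ and $t_1=\lfloor w/2\rfloor$, and let $t>w/2$. The pairs of monic polynomials $(u,v)$ with
$\deg u=t$ and $u^2v\in\mathcal A$ form a variety defined by equations of degree at most $3$, in at most $n$
variables. The map $(u,v)\mapsto u^2v$ has finite fibres. Over $\Fb$, each element of its image is divisible by
$u_1^2$ for some monic $u_1$ of degree $t_1$. So the variety has dimension at most $t_1+(z-2t_1)=z-t_1$.

By (\ref{bezout}), the proportion in question is at most $n3^nQ^{-t_1}$. The ratio $t_1/n$ has a positive limit
depending only on $q$, so this is $O(Q^{-\delta n})$ for large $e$. The squares of polynomials of degree between
$1$ and $w/2$ account for a proportion at most $\sum_{t\geq1}Q^t Q^{-2t}\leq1/2$. So some element is squarefree.
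\end{proof}

\begin{Proposition}\label{primes}
Let $r$ be admissible, let $\alpha\in V_b^r$ be good, and let $\zeta\in V_{b+1}^r$. Put
$$S=\{T^n+E:\ E\in R_{<n},\ E\,\tau(\alpha)=\zeta\}.$$
Then, uniformly in $\alpha$ and $\zeta$,
$$|S\cap\DD_n|=\frac{Q^{n-rb}}n\big(1+O(Q^{-\delta n})\big).$$
\end{Proposition}

\begin{proof}
By Lemma \ref{onto}, $S$ is an affine space of dimension $n-rb\geq n/(q-1)-r$. If $\F_1$ is a proper subfield of
$\F$, then $S\cap\F_1[T]$ is empty or is an affine space over $\F_1$ of dimension at most $\dim S$. It thus has
at most $|S|^{1/2}$ elements. So it suffices to count all the primes of $R$ in $S$.

\medskip\noindent{\it Case (a).} We use Vinogradov's device of grouping terms by means of the divisor bound.
Choose representatives of the $\alpha_l$ in $R_\infty$. For $G\in R^r$, put $x_G=\sum_lG_l\tau(\alpha_l)$. By
orthogonality, the number of primes in $S$ is
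$$Q^{-rb}\sum_{G\in(R_{<b})^r}c_G\sum_{D\ \mathrm{prime},\ \deg D=n}\psi(\res(x_GD)),$$
where $|c_G|=1$ and $c_0=1$. The term $G=0$ is the main term.

For $u$ monic of degree at most $n/2$, define
\begin{align*}
N_u&=\{G\in(R_{<b})^r:\ \res(x_GE)=0\text{ for all }E\in R_{<n}\cap uR\},\\
N'_u&=\{G\in(R_{<b+w})^r:\ \res(x_GE)=0\text{ for all }E\in R_{<n-w}\cap uR\}.
\end{align*}
If $\deg(x_G-v/u)<-n$, then $G\in N_u$. So, by (\ref{hayes}), the terms $G\neq0$ contribute
$$\ll Q^{3n/4}+Q^{n-rb}\sum_u\frac{|N_u|-1}{\varphi(u)}.$$
The first term is acceptable because $r/(q-1)<1/4$.

We have $T^jN_u\subset N'_u$ for $0\leq j\leq w$. A non-zero finite-dimensional subspace of $R^r$ is never stable
under $T$. So $\dim N'_u\geq\dim N_u+w$ whenever $N_u\neq0$. In all cases,
$$|N_u|-1\leq Q^{-w}|N'_u|.$$
Let $\mathcal B$ be the kernel of the map $R_{<n-w}\to V_{b+w+1}^r$, $E\mapsto E\,\tau(\alpha)$. By
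Lemma \ref{onto}, $|\mathcal B|=Q^{n-w-r(b+w)}$, which is at least $Q^{n/2}$. The space $N'_u$ is the annihilator
of the image of $R_{<n-w}\cap uR$ under this map. Therefore
$$|N'_u|=|u|\,\frac{|\mathcal B\cap uR|}{|\mathcal B|}.$$
Each non-zero element of $\mathcal B$ has $Q^{o(n)}$ divisors, and there are at most $2Q^{n/2}$ values of $u$.
Hence
$$\sum_u\frac{|N'_u|}{\varphi(u)}\leq\frac{Q^{o(n)}}{|\mathcal B|}\big(2Q^{n/2}+Q^{o(n)}|\mathcal B|\big)=Q^{o(n)}.$$
So the second term is at most $Q^{n-rb-w+o(n)}$, which is also acceptable.

\medskip\noindent{\it Case (b).} We cut $S$ into arithmetic progressions. Put $m=n-w-1$. Let $\mathcal A$ be the
set of monic $E$ of degree $m$ such that $E\,\tau(\alpha)=0$ in $V_{b+w+1}^r$. By Lemma \ref{onto}, both
$\mathcal A$ and $S$ satisfy the hypothesis of Lemma \ref{squares}. Choose a squarefree $E\in\mathcal A$.

For $v\in R_{\leq w}$, we have $vE\in R_{<n}$ and $vE\,\tau(\alpha)=0$ in $V_{b+1}^r$. So $S$ is a union of
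$|S|/Q^{n-m}$ complete residue classes modulo $E$ of monic polynomials of degree $n$.

Let $u$ divide $E$. If $\deg u\leq w$, the proportion of elements of $S$ divisible by $u$ is $1/|u|$. If
$\deg u>w$, it is at most $Q^{-w}$, since $u$ has a divisor of degree $w$ over $\Fb$. By inclusion and exclusion,
the proportion of our classes which are prime to $E$ is
$$\frac{\varphi(E)}{|E|}+O(Q^{-w+o(n)}).$$
We have $m\leq cn$ with $c=1-1/(3q^4)$, so (\ref{sawin}) applies to each of these classes. Summing, we obtain
$$\sum_{f\in S,\ (f,E)=1}\Lambda(f)=|S|\big(1+O(Q^{-\delta n})\big).$$
Every prime in $S$ is prime to $E$. A proper prime power of degree $n$ is divisible by the square of a polynomial
of degree at least $n/3$, so such powers are negligible by Lemma \ref{squares}. Dividing by $n$ gives the result.
\end{proof}

We can now compute the moments. We write $\Sur$ for the set of surjective homomorphisms.

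\begin{Theorem}\label{moments}
Let $r$ be admissible.\par
\noindent (1) For every $\F[\gamma,\gamma^{-1}]$-module $H$ of dimension $r$ over $\F$,
$$\frac1{|\DD_n|}\sum_{D\in\DD_n}|\Sur_{\F[\gamma]}(M_D,H)|=1+O(Q^{-\delta n}).$$
(2) Let $\epsilon=0$, or let $\epsilon=1$ and $n\equiv0\pmod{q-1}$. Then
$$\frac1{|\DD_n|}\sum_{D\in\DD_n}|\Sur_\F(C_\epsilon(D),\F^r)|=Q^{-\epsilon r}+O(Q^{-\delta n}).$$
\end{Theorem}

\begin{proof}
(1) Let $\Gamma$ be the matrix of $\gamma$ on $H$. By Lemma \ref{operator}, the surjections $M_D\to H$ correspond
to the $\alpha\in V_b^r$ with independent entries such that $\Phi_D(\alpha)=\Gamma\alpha$. By
Proposition \ref{bad}, we may discard the bad $\alpha$, and there are $Q^{r(b-1)}(1+O(Q^{-w}))$ good ones.

Let $\alpha$ be good and write $D=T^n+E$. The equation prescribes $E\,\tau(\alpha)$ in $V_b^r$. It thus leaves
$Q^r$ possible values for $E\,\tau(\alpha)$ in $V_{b+1}^r$. By Proposition \ref{primes}, the number of pairs
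$(D,\alpha)$ is
$$Q^{r(b-1)}\cdot Q^r\cdot\frac{Q^{n-rb}}n\big(1+O(Q^{-\delta n})\big)=|\DD_n|\big(1+O(Q^{-\delta n})\big).$$

(2) For $\epsilon=0$, take $\gamma=1$ on $H$ in (1). Let $\epsilon=1$. By Lemma \ref{operator}, we must count the
$\alpha\in V_b^r$ with independent entries whose lifts to $V_{b+1}^r$ are fixed by $\Phi_D$. This condition does
not depend on the lift, and it implies $\Phi_D(\alpha)=\alpha$. It prescribes a single value of
$E\,\tau(\alpha)$ in $V_{b+1}^r$. So the same count applies, without the factor $Q^r$.
\end{proof}

For $0\leq t\leq\infty$, put $c_t=\prod_{j=1}^t(1-Q^{-j})$. The Cohen--Lenstra probability of rank $t$ is
$$\pi_\epsilon(t)=Q^{-t(t+\epsilon)}\frac{c_\infty}{c_t\,c_{t+\epsilon}}.$$
Let $\pi_{\epsilon,n}(t)$ be the proportion of the primes $P$ of $A$ of degree $en$ for which $\rho_\epsilon=t$.
When $\epsilon=1$, we take $n$ divisible by $q-1$.

\begin{Proposition}\label{law}
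Let $r$ be admissible.\par
\noindent (1) For $0\leq t\leq r$, we have
$\limsup_n|\pi_{\epsilon,n}(t)-\pi_\epsilon(t)|\leq4Q^{-r(r+1)/2}$.\par
\noindent (2) For $1\leq t\leq r-1$, we have $\liminf_n\pi_{\epsilon,n}(t)>Q^{-t(t+\epsilon)}$.
\end{Proposition}

\begin{proof}
Let $\qb mj$ be the number of subspaces of dimension $j$ in $\F^m$. For $m\geq1$, induction on $l$ gives
$$\sum_{j=0}^l(-1)^jQ^{j(j-1)/2}\qb mj=(-1)^lQ^{l(l+1)/2}\qb{m-1}l.$$
Apply this with $m=\rho-t$ and multiply by $\qb\rho t$. We see that the partial sums of
$$\sum_{j\geq0}(-1)^jQ^{j(j-1)/2}\qb{t+j}t\qb\rho{t+j}$$
are alternately upper and lower bounds for the indicator function of $\rho=t$.

By Theorem \ref{moments}, the mean of $\qb{\rho_\epsilon}m$ tends to $Q^{-\epsilon m}/|GL_m(\F)|$ for $m\leq r$.
So, for $t+j\leq r$, the mean of the $j$th term tends to $(-1)^jx_j$, where
$$x_j=\frac{Q^{-t(t+\epsilon)}}{c_t}\cdot\frac{Q^{-j(t+\epsilon)-j(j+1)/2}}{c_j}.$$
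The $x_j$ decrease, and $\sum_{j\geq0}(-1)^jx_j=\pi_\epsilon(t)$ by Euler's identity. Hence $\pi_\epsilon(t)$ and
all the limit points of $\pi_{\epsilon,n}(t)$ lie between two consecutive partial sums which differ by $x_{r-t}$.
Since $c_\infty>1/2$, we have $x_{r-t}\leq4Q^{-r(r+1)/2}$. This proves (1). For (2), we use
$$x_0-x_1=\frac{Q^{-t(t+\epsilon)}}{c_t}\Big(1-\frac{Q^{-t-\epsilon}}{Q-1}\Big)>Q^{-t(t+\epsilon)},$$
which holds because $c_t\leq1-1/Q$.
\end{proof}

For example, take $q=101$ and $e=1$. Then $r=24$ is admissible, and the error in (1) is at most
$4\cdot101^{-300}$.

Let $\beta(j)$ be the Bernoulli--Goss polynomials and $B(j)$ the Bernoulli--Carlitz numbers, as in \cite{ANG}. By
Goss and Sinnott \cite{GS}, $\rho_0\geq1$ if and only if $P$ divides $\beta(i)$. By Okada \cite{OKA}, if $q-1$
divides $i$ and $\rho_1\geq1$, then $P$ divides $B(q^d-1-i)$. So Proposition \ref{law}, with $r=2$ and $t=1$,
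gives:

\begin{Theorem}\label{irregular}
Let $q\geq4$. Take $e=1$ if $q\geq11$, and $e=e_0(q)$ otherwise. Let $d=en$ be large, and put
$i=(q^d-1)/(q^e-1)$.\par
\noindent (1) For a proportion at least $q^{-e}$ of the primes $P$ of degree $d$, $P$ divides $\beta(i)$ and $p$
divides $|Cl^0(K_P)|$.\par
\noindent (2) Suppose that $q-1$ divides $n$. Then, for a proportion at least $q^{-2e}$ of them, $P$ divides
$B(q^d-1-i)$ and $p$ divides $|Cl(O)|$.
\end{Theorem}

\section{Quadratic Function Fields}

In this section $p\geq5$ and $\F=\F_q$, so that $R=A$. We put $\overline A=\Fb[T]$ and $\kappa=(p-1)/2\geq2$. We
now let $b=\lceil n/2\rceil$. We take $h=b$ or $h=b+1$, the second choice being allowed only for even $n$. Thus
$2h-2\leq n\leq2h$. For $D\in A$ monic of degree $n$, let
$$N_h(D)=|\{\alpha\in V_h:\ D^\kappa\alpha^p=\alpha\}|.$$
Fixed vectors of a $p$-linear map which are independent over $\F_p$ are independent over $\F_q$. Hence
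$N_h(D)\leq p^h$.

Suppose that $D$ is squarefree, and put $k_D=k(\sqrt D)$ and $O_D=A[\sqrt D]$. We have
$(\alpha\sqrt D)^p=D^\kappa\alpha^p\sqrt D$, and the $H^1$ of the structure sheaf of the curve is $V_b\sqrt D$.
Over $\Fb$, the vectors fixed by Frobenius form $\Hom(J[p],\F_p)$, where $J$ is now the Jacobian of $k_D$
\cite{SER}. Taking Galois invariants gives the first formula below. The second follows from the proof of
Lemma \ref{operator} (2), with the $p$th power in place of $\tau$:
\begin{equation}\label{quadcount}
N_b(D)=|Cl^0(k_D)[p]|,\qquad N_{b+1}(D)=p\,|Cl(O_D)[p]|\quad(n\text{ even}).
\end{equation}

For $\alpha\in V_h$, write $\VV_\alpha\simeq\OO(a)\oplus\OO(h-a)$ with $a=a(\alpha)\leq h/2$. By
Lemma \ref{types}, each value of $a$ is taken by $O(q^{2a})$ elements $\alpha$. For $t\geq0$, let
$$W_t=\{u\in A_{\leq t}:\ \deg\{u\alpha\}\leq t-h\}.$$
Twisting (\ref{extension}) by $\OO(t-h)$ shows that $W_t$ is a quotient of $H^0(\OO(t-a)\oplus\OO(t-h+a))$, and
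is equal to it when $t<h$. So $W_t=0$ for $t<a$, $W_a\neq0$, and $\dim W_t\leq2(t-a+1)$ for $t\geq a$. The same
holds over $\Fb$.

For fixed $\alpha$, the coordinates of $D^\kappa\alpha^p\in V_h$ are $h-1$ forms of degree $\kappa$ in
$D\in\overline A_{\leq n}$. For a linear subspace $L$ of $\overline A_{\leq n}$, let $\Sigma(L)$ be the set of
common zeros in $L$ at which the Jacobian matrix of the restricted forms has rank $<h-1$. Put
$\Sigma=\Sigma(\overline A_{\leq n})$.

\begin{Lemma}\label{singular}
We have $\dim\Sigma\leq2h+3-(2+1/\kappa)a$.
\end{Lemma}

\begin{proof}
Let $D\in\Sigma$ be non-zero, of degree $m$. Choose a representative of $\alpha$, and write
$D^\kappa\alpha^p=G+\eta$ with $G\in\overline A$ and $\deg\eta\leq-h$. The condition on the rank gives a non-zero
$F\in\overline A_{\leq h-2}$ such that
$$\res(FED^{\kappa-1}\alpha^p)=0\qquad\text{for all }E\in\overline A_{\leq n}.$$
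So $\{F(G+\eta)/D\}$ has degree $<-m$. As $F\eta/D$ also has degree $<-m$, so does $\{FG/D\}$. Hence $D$ divides
$FG$, and
$$\deg\gcd(D,G)\geq m-h+2.$$
The derivative of $\alpha^p$ is zero, so differentiating $D^\kappa\alpha^p=G+\eta$ gives
$$DG'-\kappa D'G=\kappa D'\eta-D\eta'.$$
The left side is a polynomial divisible by $\gcd(D,G)$. The right side has degree at most $m-h-1$. So both sides
vanish, that is, $(G/D^\kappa)'=0$.

Thus $G/D^\kappa=(v/u)^p$, with $u$ monic and prime to $v$. It follows that $u^p$ divides $D^\kappa$ and that
$(\alpha-v/u)^p=\eta/D^\kappa$. The second fact gives
$$\deg(u\alpha-v)\leq\deg u-\frac{h+\kappa m}p=\deg u+\frac{\kappa(2h-m)}p-h.$$
So $u\in W_t\otimes\Fb$, where $t=\deg u+\lfloor\kappa(2h-m)/p\rfloor$. In particular $t\geq a$.

For given $m$ and $t$, the polynomial $u$ lies in a space of dimension at most $2(t-a+1)$. For given $u$, the
polynomial $D$ is a multiple of a fixed polynomial of degree at least $(p/\kappa)\deg u$. It therefore lies in a
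space of dimension at most
$$m+1-(p/\kappa)\deg u\leq2h+1-(p/\kappa)t.$$
Since $p/\kappa=2+1/\kappa$, the sum of the two dimensions is at most $2h+3-2a-t/\kappa$. We conclude with
$t\geq a$.
\end{proof}

\begin{Lemma}\label{section}
If $L$ has codimension $c$, then $\dim\Sigma(L)\leq\dim\Sigma+c$.
\end{Lemma}

\begin{proof}
Suppose not. Cut the cone $\Sigma(L)$ by a general linear space of codimension $\dim\Sigma$. This gives a
projective variety $Y\subset\mathbb P(\Sigma(L))$, of dimension at least $c$, which does not meet
$\mathbb P(\Sigma)$. Let $I\subset Y\times\mathbb P(\overline A_{\leq h-2})$ be the closed set of pairs $(D,F)$ such
that the differential at $D$ of the form $\res(FD^\kappa\alpha^p)$ vanishes on $L$. It maps onto $Y$, so
$\dim I\geq c$.

The derivatives of this form in $c$ directions complementary to $L$ are sections of $\OO(\kappa-1,1)$. This bundle
is ample, since $\kappa\geq2$. So these sections have a common zero on $I$. That gives a point of $Y$ in
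$\mathbb P(\Sigma)$, a contradiction.
\end{proof}

\begin{Lemma}\label{hooley}
There is a constant $C=C(\kappa)$ with the following property. Let $f_1,\dots,f_c$ be polynomials over $\F_q$ of
degree at most $\kappa$ in $N$ variables, and let $2\leq\ell\leq N-c$. Suppose that the common zeros of their
parts of degree $\kappa$, at which the Jacobian matrix of these parts has rank $<c$, form a set of dimension at
most $N-c-\ell$. Then the number of common zeros of the $f_j$ in $\F_q^N$ differs from $q^{N-c}$ by at most
$C^Nq^{N-c-(\ell-1)/2}$.
\end{Lemma}

\begin{proof}
Put $z=N-c$. The parts of degree $\kappa$ define a complete intersection $Z_\infty\subset\mathbb P^{N-1}$ of
dimension $z-1$, with singular locus of dimension at most $z-\ell-1$. So the homogenized equations define a
complete intersection $Z\subset\mathbb P^N$ of dimension $z$, with singular locus of dimension at most $z-\ell$.

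We use the theorem of Hooley and Katz (\cite{HOO}; see \cite{GL}, section 6). For a complete intersection of
dimension $z$ with singular locus of dimension at most $z'$, the number of points differs from
$|\mathbb P^z(\F_q)|$ by at most $q^{(z+z'+1)/2}$ times the sum of the Betti numbers of the variety and of
$\mathbb P^z$. By Katz (\cite{KAT}, Theorem 12), the compactly supported Betti numbers of an affine variety defined
by $c$ equations of degree at most $\kappa$ in $N$ variables have sum at most $3(\kappa+2)^{N+c}$. We apply this
to the standard affine strata of $Z$ and $Z_\infty$, and subtract the two point counts.
\end{proof}

\begin{Theorem}\label{quadratic}
Let $p\geq5$. There is a constant $q_0(p)$ such that the following holds for every power $q\geq q_0(p)$ of $p$. As
$D$ runs over the monic squarefree polynomials of degree $n$ in $\F_q[T]$:\par
\noindent (1) the mean of $|Cl^0(k_D)[p]|$ is $2+O(q^{-\delta n})$;\par
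\noindent (2) for even $n$, the mean of $|Cl(O_D)[p]|$ is $1+1/p+O(q^{-\delta n})$.
\end{Theorem}

\begin{proof}
Put $w=\lfloor h/(8p)\rfloor$. We count the pairs $(D,\alpha)$ with $D$ squarefree and
$D^\kappa\alpha^p=\alpha$ in $V_h$, according to the value of $a=a(\alpha)$.

\medskip\noindent{\it The range $a<w$.} Since $W_a\neq0$, we can write $\alpha=v/u+\eta$, with $v/u$ in lowest
terms, $\deg u\leq a$ and $\deg\eta\leq a-h$. We have $\kappa n\leq(p-1)h$, so $\deg(D^\kappa\eta^p)\leq pa-h$. The
equation therefore shows that the fractional part of $D^\kappa(v/u)^p-v/u$ has degree at most $pa-h<-pa$. Its
denominator divides $u^p$, so this fractional part is zero.

Consequently, at a root of $u$ of multiplicity $\mu$, the polynomial $D^\kappa$ vanishes to order $(p-1)\mu$. So
$D$ vanishes there to order $2\mu$. As $D$ is squarefree, $u$ is constant, and $\alpha=\eta$ in $V_h$.

If $\alpha\neq0$, put $j=-\deg\eta<h$. Comparing degrees in the equation gives $\kappa n-pj=-j$, that is,
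$j=n/2$. This forces $h=b+1$ and $\alpha\in\F_pT^{-b}$. Conversely, these $\alpha$ have $a\leq1$ and are solutions
for every $D$. So this range contributes exactly $1$ to $N_b(D)$, and exactly $p$ to $N_{b+1}(D)$.

\medskip\noindent{\it The range $w\leq a<h/2-w$.} The cone $D^\kappa\alpha^p=0$ in $\overline A_{\leq n}$ has
dimension at most $\max(n+2-h,\dim\Sigma)$. The variety $D^\kappa\alpha^p=\alpha$ satisfies the same bound, as we
see by intersecting its projective closure with the hyperplane at infinity. By (\ref{bezout}) and
Lemma \ref{singular}, the number of pairs in this range is
$$\ll\kappa^n\sum_aq^{2a}\big(q^{n-h}+q^{2h-(2+1/\kappa)a}\big)\ll n\kappa^nq^{n-w/\kappa}.$$

\medskip\noindent{\it The range $a\geq h/2-w$.} This range contains $q^{h-1}(1+O(q^{-2w}))$ elements $\alpha$. For
each of them, Lemma \ref{singular} gives
$$\dim\Sigma\leq h+3-\frac h{p-1}+3w\leq h+3-5w.$$
We detect squarefree $D$ by the sum $\sum_{u^2\mid D}\mu(u)$, where $\mu$ is now the M\"obius function. Since
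$N_h(D)\leq p^h$, the terms with $\deg u>w$ contribute $O(p^hq^{n-w})$ in all.

Let $t=\deg u\leq w$, and write $D=u^2(T^{n-2t}+E)$ with $E\in A_{<n-2t}$. We have $h-1$ equations in the $n-2t$
coefficients of $E$. Their parts of degree $\kappa$ are our forms, restricted to $L=u^2\overline A_{<n-2t}$. This
subspace has codimension $2t+1$. By Lemma \ref{section}, and since $n\geq2h-2$,
$$(n-2t)-(h-1)-\dim\Sigma(L)\geq5w-4t-5\geq w-5.$$
By Lemma \ref{hooley}, the number of such $D$ is $q^{n-2t-h+1}(1+O(C^nq^{-w/2}))$. We have
$\sum_{\deg u\leq w}\mu(u)q^{-2\deg u}=1-1/q$. So the number of pairs in this range is
$$q^n(1-1/q)+O\big(C^nq^{n-w/2}+p^hq^{n-w}\big).$$

We have $w\geq n/(16p)-1$. So all the error terms are $O(q^{(1-\delta)n})$ once $q$ is large in terms of $p$.
There are $q^n(1-1/q)$ monic squarefree $D$. Hence the mean of $N_b$ is $2+O(q^{-\delta n})$, and the mean of
$N_{b+1}$ is $p+1+O(q^{-\delta n})$. We conclude with (\ref{quadcount}).
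\end{proof}

For odd $n$ we have $Cl(O_D)=Cl^0(k_D)$. So, for these $q$, the ideal class number is prime to $p$ for a
proportion at least $1-1/(p-1)-o(1)$ of the imaginary fields $k_D$. The same holds for a proportion at least
$1-1/(p(p-1))-o(1)$ of the real ones.

\section{A Conjecture of Anderson}

We return to the notation of sections 1 to 4. Let $\exp$ be the Carlitz exponential. Taelman's class module of
$K_P$ is the finite $A[\Delta]$-module
$$\mathcal H_P=\frac{K_\infty}{O+\exp(K_\infty)},$$
on which $T$ acts by $x\mapsto Tx+x^q$. Its even part is the sum of the components on which $\F_q^*\subset\Delta$
does not act by the identity character $c\mapsto c$. Anderson's conjecture (\cite{AND}, \S4.12) is equivalent to
the vanishing of the $P$-torsion of this even part (\cite{AT2}, section 2). In other words, it asserts that
$$(\mathcal H_P/P\mathcal H_P)(\omega_P^j)=0\qquad\text{for all }j\not\equiv1\pmod{q-1}.$$

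The next lemma is a form of the reflection theorem of Angl\`es and Taelman \cite{AT3}. We give a direct proof.

\begin{Lemma}\label{reflection}
Let $q\geq4$, and let $D\in\DD_n$ divide $P$. Then
$$\dim_{A/PA}(\mathcal H_P/P\mathcal H_P)(\omega_P^{1+i})\geq\rho_0(D)-1.$$
\end{Lemma}

\begin{proof}
We work over $\F'=\F(\theta)\simeq A/PA$. By Lemma \ref{operator}, the $G\in\F'[T]$ of degree at most $b-2$ such
that
$$\res(G\,\Phi_D(\alpha))=\res(G\alpha)\qquad\text{for all }\alpha\in\F'((1/T))$$
form a space of dimension $\rho_0(D)$. Those of the form $G=(\theta-T)G_1$ form a subspace of dimension at least
$\rho_0(D)-1$. Take such a $G$.

Put $y'=g_\theta y$. By the normal basis theorem, the $\omega_P^{1+i}$-component of $O\otimes\F'$ is $\F'[T]y'$.
Define a linear form $\ell$ on $K_\infty\otimes\F'$ by
$$\ell(\alpha y')=\res(G_1\alpha),$$
and by $\ell=0$ on the other components. Then $\ell$ vanishes on $O\otimes\F'$. We have
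$\tau(\alpha y')=(\theta-T)\Phi_D(\alpha)y'$. Hence
$$\ell(\tau(\alpha y'))=\res(G\,\Phi_D(\alpha))=\res(G\alpha)=\ell((\theta-T)\alpha y').$$
Therefore $\ell(Tx+\tau(x))=\theta\,\ell(x)$ for all $x$.

Let $\mathcal U\subset K_\infty$ be the set of elements of degree $\leq0$ at every infinite place. It is stable
under $\Delta$ and under $\exp$. The element $y'$ has degree $(n+1)/(q-1)$. So if $\alpha y'\in\mathcal U\otimes\F'$,
then $\deg\alpha\leq-b$, and $\res(G_1\alpha)=0$. Thus $\ell$ vanishes on $\mathcal U$. For $x\in\mathcal U$, we get
$$\ell(\exp(T^jx))=\theta^j\ell(\exp x)=0.$$
As $K_\infty=\bigcup_jT^j\mathcal U$, the form $\ell$ vanishes on $\exp(K_\infty)$. So it induces a linear form on
the $\omega_P^{1+i}$-component of $\mathcal H_P\otimes_A\F'$. The map $G\mapsto\ell$ is linear and injective, which
proves the inequality.
\end{proof}

\begin{Theorem}\label{vandiver}
Let $q\geq5$. Take $e=1$ if $q\geq16$, and $e=e_0(q)$ otherwise. Let $d=en$ be large, with
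$n\not\equiv0\pmod{q-1}$, and put $i=(q^d-1)/(q^e-1)$. Then a proportion at least $q^{-4e}$ of the primes $P$ of
degree $d$ have both of the following properties:\par
\noindent - the $\omega_P^{-i}$-component of the $p$-part of $Cl^0(K_P)$ is not cyclic,\par
\noindent - $(\mathcal H_P/P\mathcal H_P)(\omega_P^{1+i})\neq0$, and so Anderson's conjecture fails for $P$.\par
\noindent In particular, the counterexamples have positive lower density among the primes of $\F_q[T]$.
\end{Theorem}

\begin{proof}
The integer $r=3$ is admissible. By Proposition \ref{law} (2) with $t=2$, we have $\rho_0=2$ for a proportion at
least $Q^{-4}$ of the primes $P$ of degree $d$. This is the first property. Lemma \ref{reflection} gives the
second, because $1+i\equiv1+n\not\equiv1\pmod{q-1}$.

The degrees $d$ which we consider have bounded gaps. So the number of counterexamples of norm at most $X$ is
$\gg X/\log X$.
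\end{proof}

The same proof applies to every $t$ with $2\leq t\leq q-3$, if $e\geq e_0(q)$. It shows that
$(\mathcal H_P/P\mathcal H_P)(\omega_P^{1+i})$ has dimension at least $t-1$ for a proportion at least $q^{-et^2}$ of
the primes of degree $d$.

Our method stops at $r=q-2$. Beyond this value, the equation $\Phi_D(\alpha)=\Gamma\alpha$ imposes about as many
conditions on $D$ as $D$ has coefficients, or more. For this reason we do not know whether the counterexamples have
positive density when $q=3$ or $q=4$, although they exist \cite{AT1}. We expect that Theorem \ref{moments} holds for
all $r$ and $e$. That would settle these two cases, and it would give the exact Cohen--Lenstra law in
Proposition \ref{law}.

\begin{thebibliography}{99}
\bibitem{AND} G. Anderson, Log-algebraicity of twisted $A$-harmonic series and special values of $L$-series in
characteristic $p$, J. Number Theory 60 (1996), 165--209.
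\bibitem{ANG} B. Angl\`es, On $L$-functions of cyclotomic function fields, J. Number Theory 116 (2006), 247--269.
\bibitem{AT1} B. Angl\`es, L. Taelman, On a problem \`a la Kummer--Vandiver for function fields, arXiv:1110.0292.
\bibitem{AT2} B. Angl\`es, L. Taelman, Arithmetic of characteristic $p$ special $L$-values (with an appendix by
V. Bosser), arXiv:1205.2794.
\bibitem{AT3} B. Angl\`es, L. Taelman, The Spiegelungssatz for the Carlitz module, arXiv:1212.3115.
\bibitem{BSW} M. Bhargava, A. Shankar, X. Wang, Geometry-of-numbers methods over global fields I: Prehomogeneous
vector spaces, arXiv:1512.03035.
\bibitem{CEZ} B. Cais, J. Ellenberg, D. Zureick-Brown, Random Dieudonn\'e modules, random $p$-divisible groups, and
random curves over finite fields, arXiv:1201.0822.
\bibitem{EVW} J. Ellenberg, A. Venkatesh, C. Westerland, Homological stability for Hurwitz spaces and the
Cohen--Lenstra conjecture over function fields, Ann. of Math. 183 (2016), 729--786.
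\bibitem{FEN} K. Feng, A note on irregular prime polynomials in cyclotomic function field theory, J. Number Theory
22 (1986), 240--245.
\bibitem{GL} S. Ghorpade, G. Lachaud, \'Etale cohomology, Lefschetz theorems and number of points of singular
varieties over finite fields, Mosc. Math. J. 2 (2002), 589--631.
\bibitem{GS} D. Goss, W. Sinnott, Class groups of function fields, Duke Math. J. 52 (1985), 507--516.
\bibitem{HAY} D. Hayes, The expression of a polynomial as a sum of three irreducibles, Acta Arith. 11 (1966),
461--488.
\bibitem{HOO} C. Hooley, On the number of points on a complete intersection over a finite field (with an appendix
by N. Katz), J. Number Theory 38 (1991), 338--358.
\bibitem{KAT} N. Katz, Sums of Betti numbers in arbitrary characteristic, Finite Fields Appl. 7 (2001), 29--44.
\bibitem{KIM} H. J. Kim, Cohen--Lenstra heuristics and vanishing of zeta functions for superelliptic curves over
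finite fields, arXiv:2610.16112.
\bibitem{LL} A. Landesman, I. Levy, The Cohen--Lenstra moments over function fields via the stable homology of
non-splitting Hurwitz spaces, arXiv:2410.22210.
\bibitem{MA} Z. Y. Ma, Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and
$S_d$-fields over $\F_q[t]$, arXiv:2611.23721.
\bibitem{GIR} D. Niedbala Giraudin, An infinite family of counterexamples to Goss's conjecture on $L$-functions of
cyclotomic function fields, arXiv:2609.37466.
\bibitem{OKA} S. Okada, Kummer's theory for function fields, J. Number Theory 38 (1991), 212--215.
\bibitem{POL} P. Pollack, Irreducible polynomials with several prescribed coefficients, Finite Fields Appl. 22
(2013), 70--78.
\bibitem{SAW1} W. Sawin, Square-root cancellation for sums of factorization functions over squarefree progressions
in $\F_q[t]$, arXiv:2102.09730.
\bibitem{SAW2} W. Sawin, The asymptotic in Waring's problem over function fields via a singular locus in the circle
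method, arXiv:2412.14053.
\bibitem{SER} J.-P. Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$, Symposium
internacional de topolog\'ia algebraica, Mexico (1958), 24--53.
\end{thebibliography}
\end{document}
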